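\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate, hyperref}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\cZ{\mathcal{Z}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\Sp{\mathbb{S}}
\def\MF{\mathcal{MF}}
\def\CP{\mathcal{CP}}
\def\PV{\mathcal{PV}^{\bullet}}
\def\HP{\mathit{HP}}
\def\SL{\operatorname{SL}(2,\C)}
\def\Xirr{X_{\operatorname{irr}}}
\def\Cl{\operatorname{Cl}}
\def\Tw{\operatorname{Tw}}
\def\Crit{\operatorname{Crit}}
\def\End{\operatorname{End}}
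\def\Hom{\operatorname{Hom}}
\def\red{\operatorname{red}}
\def\tr{\operatorname{Tr}}
\def\del{\partial}
\def\uu{(\!(u)\!)}

\begin{document}

\title[Gluing matrix factorizations]{Gluing matrix factorizations, and a categorification of $\SL$ Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The intersection of two complex Lagrangians is locally the critical locus of a holomorphic function. So are the moduli spaces of irreducible flat $\SL$ connections on a three-manifold, and of stable bundles on a Calabi-Yau threefold. We prove that, given a suitable orientation, the categories of matrix factorizations of these functions glue to a sheaf of $\Z/2$-graded dg categories, with no need to pass to isotopy classes. The proof applies Kontsevich's formality theorem to a Maurer-Cartan element built from a family of finite-dimensional reductions. For a three-manifold there is a preferred orientation. We obtain a category-valued invariant, and show that the periodic cyclic complex of the underlying sheaf recovers the $\SL$ Floer cohomology of Abouzaid and Manolescu.
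\end{abstract}

\maketitle

\section{Introduction}

In \cite{AM}, Abouzaid and Manolescu defined the sheaf-theoretic $\SL$ Floer cohomology $\HP^*(Y)$ of a closed, connected, oriented three-manifold $Y$. A Heegaard splitting presents the irreducible character variety $\Xirr(Y)$ as the intersection of two complex Lagrangians. Such an intersection is a d-critical locus \cite{Joyce}: it is covered by {\em critical charts} $(U,f)$, in which it appears as the critical locus of a holomorphic function $f: U \to \C$. By \cite{Bussi, BBDJS}, the sheaves of vanishing cycles $\PV_{U,f}$ glue to a perverse sheaf $P^{\bullet}(Y)$, and $\HP^*(Y)$ is its hypercohomology.

This theory was intended as a step towards a five-dimensional gauge theory, which should assign a category to a three-manifold. Accordingly, it is predicted in \cite[Section 9.2]{AM} that $\HP^*$ can be categorified. There is a natural candidate in each chart, namely the $\Z/2$-graded dg category of matrix factorizations of $f$, whose periodic cyclic homology is the vanishing cohomology \cite{Efimov}. Kapustin and Rozansky \cite{KR} proposed that a global version of it should be the category of morphisms between two complex Lagrangians, and Bussi \cite[Introduction]{Bussi} asked for its construction as a sheaf on their intersection. The same gluing problem arises in Donaldson-Thomas theory, where it goes back to Kontsevich-Soibelman and To\"en; see \cite{Toen, HHR}.

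The difficulty is that the transition maps between charts are far from unique, and do not satisfy the cocycle condition. For vanishing cycles this is harmless, because an automorphism of a chart acts by a sign, and perverse sheaves can be glued from data on triple overlaps. For dg categories one needs coherent homotopies on overlaps of every order. The closest earlier result is due to Hennion, Holstein and Robalo \cite{HHR}. They glued matrix factorizations over suitably oriented $(-1)$-shifted symplectic stacks {\em up to isotopy}, that is, after identifying functors which can be joined by a family.

The purpose of this paper is to glue the categories themselves. We work with critical loci of {\em Fredholm functions}, which are holomorphic functions on Banach manifolds with Fredholm Hessian (Definition~\ref{def:fredholm}). These include:
\begin{itemize}
\item every intersection of two complex Lagrangians in a complex symplectic manifold;
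\item moduli spaces of stable bundles on compact Calabi-Yau threefolds and, for projective threefolds with $H^1(\cO)=0$, finite type moduli spaces of stable sheaves;
\item the character varieties $\Xirr(Y)$.
\end{itemize}
As in \cite{HHR}, a refinement of Joyce's orientations is required. We call it a {\em categorical orientation} (Definition~\ref{def:orientation}). In the examples above, one exists if two successive obstructions vanish, in $H^2(X;\Z/2)$ and $H^3(X;\C^*)$.

For a chart $(U,f)$ of dimension $n$, let $\MF(U,f)$ be the sheaf on $\Crit(f)$ of idempotent complete dg categories of matrix factorizations, linear over the Clifford algebra $\Cl_n$. The Clifford algebra plays the role of the shift by $n$ in $\PV_{U,f}$, and can be ignored when $n$ is even. Our main result is:

\begin{theorem}
\label{thm:main}
Let $X$ be the critical locus of a Fredholm function, equipped with a categorical orientation. To these data one can associate a sheaf $\MF_X$ of $\Z/2$-graded dg categories on $X$, well-defined up to equivalence. Near any point of any critical chart $(U,f)$, it is equivalent to $\MF(U,f)$. On stalks, these equivalences differ from one another by Kn\"orrer periodicity and by pull-back under isomorphisms of charts.
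\end{theorem}

The simplest categorical orientations come from {\em polarizations}. Roughly, a polarization is a topological vector bundle $V \to X$ which can serve as the tangent bundle of all the charts at once. In this case we recover the perverse sheaf.

\begin{theorem}
\label{thm:cyclic}
Suppose that the categorical orientation comes from a polarization $V$ of even rank. Let $P^{\bullet}$ be the perverse sheaf of \cite{BBDJS} for the orientation $\det V^*$, and let $\CP_X$ be the sheaf of periodic cyclic chains of $\MF_X$, as defined in Section~\ref{sec:cyclic}. Then
$$\CP_X \cong P^{\bullet} \otimes \C\uu$$
in the derived category of $\Z/2$-graded complexes of sheaves on $X$.
\end{theorem}

For three-manifolds no hypothesis is needed.

\begin{theorem}
\label{thm:three}
Let $Y$ be a closed, connected, oriented three-manifold.

$(a)$ The space $\Xirr(Y)$ has a preferred categorical orientation. The resulting sheaf $\MF(Y)$, and its category of global sections $\mathcal{C}(Y)$, are invariants of $Y$ up to equivalence.

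$(b)$ The orientation comes from a polarization near any compact set $K \subset \Xirr(Y)$, and there the sheaf of periodic cyclic chains is $P^{\bullet}(Y) \otimes \C\uu$. For all $K$ in a suitable exhaustion, its hypercohomology over $K$ is $\HP^*(Y) \otimes \C\uu$.
\end{theorem}

Here is the idea of the proof. Charts cannot be chosen consistently in a holomorphic way, but they can be chosen in a smooth family, over a manifold $B$. We show that the functions in this family are the first term of a series $S = S_0 + S_1 + \dots$, where $S_k$ is a $k$-form on $B$ with values in holomorphic $k$-vector fields. The term $S_1$ is a connection that preserves the functions, and the later terms account for its failure to be flat. Once gradings are reduced modulo $2$, the series $S$ is a Maurer-Cartan element. The formality theorem turns it into a sheaf of curved $A_\infty$-algebras, by a finite sum, and we take twisted complexes over this sheaf.

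Several of the ingredients come from elsewhere. The use of formality to glue categories goes back to Kontsevich \cite{KontsevichAlg}, and its use to produce curved $A_\infty$-algebras to Cattaneo and Felder \cite{CF}. Maurer-Cartan elements measuring the failure of holomorphicity already appear in \cite{KR}. Our formula for $S$ is a tree-level effective action in the Batalin-Vilkovisky formalism, for a family of gauge fixings; compare \cite{Costello, BCM}. Finite-dimensional reductions of the Chern-Simons functional were used in \cite{JS, KL}, and ordered covers twisted by quadratic forms in \cite{ACGK}.

\begin{remark}
Our results are complex analytic, and do not cover an abstract $(-1)$-shifted symplectic stack, as \cite{HHR} does. Also, the cyclic chains in Theorem~\ref{thm:cyclic} are completed in a way suited to holomorphic functions. Their definition uses the fact that the operations in our categories are polydifferential operators.
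\end{remark}

The paper is organized as follows. Section~\ref{sec:fredholm} introduces Fredholm functions and categorical orientations. In Section~\ref{sec:master} we construct the series $S$, and in Section~\ref{sec:categories} we turn it into a category. Section~\ref{sec:stab} treats the effect of adding a quadratic form. Theorems~\ref{thm:main}, \ref{thm:cyclic} and \ref{thm:three} are proved in Sections~\ref{sec:gluing}, \ref{sec:cyclic} and \ref{sec:three}. Section~\ref{sec:further} lists some open problems.

\section{Fredholm functions}
\label{sec:fredholm}

\subsection{Definitions}

\begin{definition}
\label{def:fredholm}
A {\em Fredholm function} consists of a complex Banach manifold $\cZ$, a holomorphic Banach bundle $\F$ with a holomorphic injection $\F \to T^*\cZ$ (whose image need not be closed), and a holomorphic function $W: \cZ \to \C$. A holomorphic function is called {\em admissible} if its differential is a holomorphic section of $\F$. We require that:
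\begin{itemize}
\item $W$ is admissible, and $X = \Crit(W)$ is Hausdorff, second countable and finite-dimensional;
\item for $x \in X$, the Hessian $H_x: T_x\cZ \to \F_x$ is Fredholm of index zero;
\item the elements of $\F_x$ separate the points of $T_x \cZ$, and each is the differential of an admissible germ.
\end{itemize}
\end{definition}

Only the germ along $X$ matters, and we normalize $W$ to vanish at the points of $X$. Thus it suffices to be given the closed form $dW$.

A {\em reduction} at $x \in X$ is a germ of a map $\pi: \cZ \to V$ to a finite-dimensional vector space, with admissible components, such that the operator
\begin{equation}
\label{eq:bordered}
T_x\cZ \oplus V^* \to \F_x \oplus V, \qquad (w,p) \mapsto (H_x w - p \circ D\pi, \ D\pi (w))
\end{equation}
is invertible. Here $D$ is the derivative on $\cZ$. Since the index is zero, this says that $D\pi$ is onto, and that $H_x$ has no radical on $Q = \ker D\pi$. We then have $T_x \cZ = Q \oplus Q^{\perp}$, the complement being taken with respect to $H_x$.

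By the implicit function theorem, the equations
\begin{equation}
\label{eq:lagrange}
DW(z) = p \circ D\pi(z), \qquad \pi(z) = v
\end{equation}
determine $z$ and $p$ as holomorphic functions of $v$. The points $z(v)$ form a submanifold $U_{\pi} \supset X$, tangent to $Q^{\perp}$. The function $f(v) = W(z(v))$ has differential $p$, so $\pi$ identifies the germ of the analytic space $X$ with $\Crit(f)$.

These are the charts of a d-critical structure on $X$. Indeed, suppose that an open part of $X$ is embedded in a manifold $U$ with ideal $I$, and that $j: U \to \cZ$ extends its inclusion. Since $DW \circ j$ vanishes modulo $I$, Taylor's formula shows that
\begin{equation}
\label{eq:dcrit}
W \circ j \in \cO_U / I^2
\end{equation}
does not depend on $j$. This class is the d-critical structure, in the sense of \cite{Joyce}.

\subsection{Examples}

\begin{example}
\label{ex:lag}
Let $L_0, L_1$ be complex Lagrangians in $(M, \omega)$. Take $\cZ$ to be the space of $C^1$ paths $\gamma$ from $L_0$ to $L_1$, let $\F_{\gamma} = C^0(\gamma^*T^*M)$, and let $W$ be the symplectic action. Then $X = L_0 \cap L_1$. The Hessian is $d/ds$, with kernel $TL_0 \cap TL_1$ and cokernel $TM/(TL_0 + TL_1)$. The integrals $\int g(s, \gamma(s)) ds$ provide enough admissible functions.

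Choose Darboux coordinates in which $L_0 = \{p=0\}$ and $L_1 = \{p = df(q)\}$. Then $W = f(q(1)) - \int p\, dq$, and $\pi = \int q \, ds$ is a reduction. The manifold $U_{\pi}$ consists of the paths $s \mapsto (q, s\, df(q))$, on which $W=f$. Thus we recover the charts used in \cite{Bussi, AM}.
\end{example}

\begin{example}
\label{ex:cs}
For a three-manifold $Y$, take $\cZ$ to be a neighborhood of the irreducible flat connections in the space of $L^2_3$ connections with group $\SL$, modulo gauge. Let $\F_A$ consist of the adjoint-valued $2$-forms $\beta$ of class $L^2_2$ with $d_A \beta = 0$, and let $W$ be the Chern-Simons functional. Its differential is the curvature, and $X = \Xirr(Y)$ as an analytic space; cf.\ \cite{GM}. The Hessian has kernel $H^1_A$ and cokernel $H^2_A$, which are dual to each other. On a Coulomb slice, the linear functions $a \mapsto \int \tr(a \wedge \beta)$ are admissible.
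\end{example}

\begin{example}
\label{ex:cy}
The same description applies to the holomorphic Chern-Simons functional on a compact Calabi-Yau threefold, with $\bar\del$-operators and $(0,2)$-forms of high Sobolev class. We can take $X$ to be any Hausdorff open set in the moduli space of simple bundles of a given topological type. For a projective threefold with $H^1(\cO)=0$, a finite type moduli space of stable sheaves can be identified with such an open set; see \cite[Theorem 5.3 and Chapter 9]{JS}.
\end{example}

\subsection{Categorical orientations}

\begin{definition}
A {\em flag system} consists of a locally finite closed cover $X_1, X_2, \dots$ of $X$, and continuous subbundles $\Lambda_i \subset \F|_{X_i}$ of finite rank, such that:
\begin{itemize}
\item the Hessian has no radical on the annihilator $Q_i \subset T\cZ$ of $\Lambda_i$;
\item for $i<j$, we have $\Lambda_i \subset \Lambda_j$ over $X_i \cap X_j$.
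\end{itemize}
A {\em polarization} is a flag system whose cover has a single member.
\end{definition}

Put $V_i = Q_i^{\perp}$, and for $i<j$ let $E_{ij}$ be the orthogonal complement of $Q_j$ in $Q_i$. The Hessian makes $E_{ij}$ a {\em quadratic bundle}, that is, a complex bundle with a non-degenerate symmetric form. We have
\begin{equation}
\label{eq:sums}
V_j = V_i \oplus E_{ij}, \qquad E_{ik} = E_{ij} \oplus E_{jk}.
\end{equation}

Let $\Cl_n$ be the algebra with odd generators $\gamma_1, \dots, \gamma_n$ and relations $\gamma_a \gamma_b + \gamma_b \gamma_a = \delta_{ab}$. A {\em spinor bundle} for a quadratic bundle $E$ of rank $n$ is a bundle $\Sp$ of invertible graded $(\Cl(E), \Cl_n)$-bimodules, with a flat structure on the line bundle $\det \Sp$. Isomorphisms are required to be even, and to preserve the flat structure. For example, a spin structure on $E$ gives a spinor bundle. In the smooth setting, an orthogonal connection $(\omega_{ab})$ on $E$ induces a unique compatible connection on $\Sp$ that is the flat one on $\det \Sp$. In suitable frames it is $\frac12 \sum \omega_{ab}\gamma_a\gamma_b$.

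\begin{definition}
\label{def:orientation}
A {\em categorical orientation} is a concordance class of flag systems equipped with spinor bundles $\Sp_{ij}$ for the $E_{ij}$, and with isomorphisms $\Sp_{ij} \otimes \Sp_{jk} \cong \Sp_{ik}$ that are associative on quadruple overlaps. A concordance is a set of such data over $X \times [0,1]$ which is a product near the ends.
\end{definition}

In particular, a polarization determines a categorical orientation. In the three examples, flag systems always exist. With respect to an $L^2$ Hermitian product, the Hessian is an antilinear self-adjoint operator with discrete spectrum. Choose $0< \lambda_1 \leq \lambda_2 \leq \dots$ and a cover such that $\lambda_i$ is not an eigenvalue over $X_i$, and let $Q_i$ be spanned by the eigenvectors with eigenvalue outside $[-\lambda_i, \lambda_i]$.

By using the dual cells of a fine triangulation, we can make all non-empty overlaps contractible. Over a contractible set there are two spinor bundles, which differ by a parity shift, and each has automorphism group $\C^*$. Hence the obstruction to choosing the isomorphisms in Definition~\ref{def:orientation} is a \v{C}ech class in $H^2(X;\Z/2)$. The obstruction to making them associative is then a class in $H^3(X;\C^*)$.

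\section{The master equation}
\label{sec:master}

\subsection{Potentials}
Let $V$ be a smooth complex vector bundle over a manifold $B$. We write $b$ for a point of $B$, $d$ for the de Rham differential of $B$, and $v^a$ for fiber coordinates in a local trivialization. Let $\A_V$ be the sheaf, on the total space of $V$, of forms in the variables $db$ whose coefficients are smooth in $b$ and holomorphic in $v$. Fiberwise polyvector fields are polynomials in odd variables $\theta_a = \del/\del v^a$, which anticommute with the $db$. Odd derivatives act from the left.

\begin{definition}
A {\em potential} on an open subset of $V$ is given in each trivialization by a sum $S = \sum_{k \geq 0} S_k \in \A_V[\theta]$, with $S_k$ of degree $k$ in $db$ and of degree $k$ in $\theta$, satisfying the {\em master equation}
\begin{equation}
\label{eq:master}
dS + \sum_a \frac{\del S}{\del \theta_a} \frac{\del S}{\del v^a} = 0.
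\end{equation}
Under a change of trivialization $v' = g(b)v$, it changes by the addition of $\theta \cdot g^{-1}dg\, v$.
\end{definition}

Equation~\eqref{eq:master} is the Maurer-Cartan equation $dS + \frac12[S,S]=0$ for the Schouten bracket. The term $f = S_0$ is a family of holomorphic functions. The term $S_1 = \sum \theta_a \xi^a$ is a non-linear connection, with horizontal curves $dv^a = \xi^a$. In form degree one, \eqref{eq:master} says that parallel transport preserves $f$.

\begin{example}
Let $E$ be a quadratic bundle with an orthogonal connection $\omega$, of curvature $R$. In orthonormal coordinates $y$, with odd partners $\eta$, set
\begin{equation}
\label{eq:SE}
S_E = q - \eta \cdot \omega y + \tfrac12\, \eta \cdot R \eta, \qquad q = \tfrac12\, y \cdot y.
\end{equation}
This is a potential. The parts of \eqref{eq:master} of degree $0$, $1$ and $2$ in $\eta$ are the antisymmetry of $\omega$, the formula $R = d\omega + \omega^2$, and the Bianchi identity. For direct sums we have $S_{E \oplus E'} = S_E + S_{E'}$.
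\end{example}

A potential defines a differential
$$D_S = d + \sum_a \Bigl( \frac{\del S}{\del \theta_a} \frac{\del}{\del v^a} + \frac{\del S}{\del v^a}\frac{\del}{\del \theta_a} \Bigr).$$
Its part of form degree zero is the Koszul differential $\delta_f = \sum (\del f/\del v^a)\, \del/\del \theta_a$. Let $T$ have degree $k \geq 1$ in $db$ and degree $k+1$ in $\theta$. The time-one flow of $\dot S = D_S T$ is the usual {\em gauge transformation} of Maurer-Cartan elements. It is given by a finite sum, leaves $S_0, \dots, S_{k-1}$ unchanged, and adds $\delta_f T$ to $S_k$.

Now let $S$ be a potential on $V \oplus E$, such that $S_0$ has a non-degenerate critical point along each fiber of $E$. We write $\red S$ for the critical value of $S|_{\eta=0}$ as a function of $y$. This makes sense because $S - S_0$ is even and nilpotent, so the critical point can be corrected order by order.

\begin{lemma}
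\label{lem:equivariant}
If $T' = T|_{\eta=0}$ does not depend on $y$, then transforming $S$ by $T$ has the effect of transforming $\red S$ by $T'$.
\end{lemma}

\begin{proof}
The derivative of a critical value with respect to a parameter is the partial derivative at the critical point. Thus $\red S$ changes at the rate $D_S T$, evaluated at $\eta = 0$ and the critical $y$. There, $\del T/\del y$ and $\del S/\del y$ vanish, and the remaining terms add up to $D_{\red S} T'$.
\end{proof}

\subsection{Families of reductions}
Fix a closed topological embedding $t$ of $X$ in a Euclidean space $B$. Let $V$ be a smooth bundle defined near $t(X)$. A {\em family of reductions} is a map $\pi(b,z) \in V_b$, defined near the points $(t(x),x) \in B \times \cZ$, such that each $\pi(b, \cdot)$ is a reduction, and such that $\pi$ and its $\F$-valued derivative depend smoothly on $b$. We embed $X$ in $V$ by
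$$\iota(x) = (t(x), \pi(t(x),x)).$$
The same definitions apply over a closed subset of $X$. The word ``near'' will refer to germs along its image in $B$, in $B \times \cZ$, or in $V$.

\begin{proposition}
\label{prop:effective}
For a family of reductions $\pi$, let $S_{\pi}$ be the critical value of
\begin{equation}
\label{eq:effective}
W(z) + p \cdot (v - \pi(b,z)) + \theta \cdot d\pi(b,z)
\end{equation}
as a function of $z \in \cZ$ and $p \in V_b^*$. Then:

$(a)$ $S_{\pi}$ is a potential near $X$, whose first term is the family of functions $f_b$ of the reductions.

$(b)$ Its parallel transport maps are isomorphisms of critical charts. That is, they preserve the functions, and carry $\pi(b, \cdot)|_X$ to $\pi(b', \cdot)|_X$. This remains true after gauge transformations.

$(c)$ If $(\pi, e)$ is a family of reductions with values in $V \oplus E$, then $\red S_{(\pi,e)} = S_{\pi}$.
\end{proposition}

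\begin{proof}
$(a)$ At $\theta = 0$, the critical point equations are \eqref{eq:lagrange}. The last term of \eqref{eq:effective} is a combination of admissible functions, with the even nilpotent coefficients $\theta_a db^{\mu}$. Since \eqref{eq:bordered} is invertible, there is a unique critical point $(z,p)$ which is polynomial in these coefficients. Differentiating the critical value, and using $d^2 \pi = 0$, we get
$$\frac{\del S_{\pi}}{\del v^a} = p_a, \qquad \frac{\del S_{\pi}}{\del \theta_a} = d\pi^a, \qquad dS_{\pi} = -\sum_a p_a\, d\pi^a.$$
This proves \eqref{eq:master}. Replacing $\pi$ by $g\pi$ adds $\theta \cdot g^{-1}dg\, \pi$ to \eqref{eq:effective}, and $p$ imposes the constraint $\pi = v$. This gives the transformation law.

$(b)$ We have $\xi = d\pi(b, z(v))$. On the analytic space $X$ we have $z(\pi(b,x)) = x$, so the sections $b \mapsto \pi(b,x)$ are horizontal. A gauge transformation changes $\xi$ by a vector field with coefficients in the ideal of $X$.

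$(c)$ Taking the critical value in the coordinate $y \in E$ sets the corresponding multiplier to zero. After putting $\eta=0$, what remains is \eqref{eq:effective}.
\end{proof}

\subsection{Splitting}
Fix a flag system. We extend the bundles $V_i$ and $E_{ij}$ to smooth bundles near $X_i$ and $X_i \cap X_j$, keeping the quadratic forms and the decompositions \eqref{eq:sums}. This is done for $E_{ij}$ by induction on $j-i$, and then for $V_j$ by induction on $j$. Each step is the smoothing of a bundle relative to a closed subset. Any spinor bundles inherit smooth structures from their flat frames.

The remaining choices will be made by the following principle.
\begin{itemize}
\item[(P)] Suppose that a condition is preserved by convex combinations with coefficients smooth in $b$, and can be satisfied near each point. Then a partition of unity gives a global solution. It can be chosen to extend a solution given near a closed subset.
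\end{itemize}
The cover is closed and locally finite, so points near $x$ only lie in those $X_i$ that contain $x$. For $x \in X_l$, we call the largest $j<l$ with $x \in X_j$ the {\em predecessor} of $l$ at $x$, if there is one.

As a first use of (P), we choose orthogonal connections on the $E_{ij}$ compatible with \eqref{eq:sums}. Near a point it suffices to choose them for consecutive indices.

\begin{proposition}
\label{prop:split}
There are families of reductions $\pi_i$ near $X_i$ with values in $V_i$, and potentials $S^i$ obtained from $S_{\pi_i}$ by gauge transformations, such that for $i<j$ we have, near $X_i \cap X_j$,
$$\pi_j = (\pi_i, e_{ij}), \qquad e_{ij}|_{U_{\pi_i}} = 0, \qquad S^j = S^i + S_{E_{ij}}.$$
\end{proposition}

\begin{proof}
{\em Step 1: the functions.} We construct $\pi_l$ by induction on $l$. We require the first two equalities, and also $f_l = f_i + q_{il}$ for $i<l$, where $q_{il}$ is the quadratic function in \eqref{eq:SE}. We further ask that $D\pi_l$ be close, at the points of $X_l$, to the projection onto $V_l$ along $Q_l$. The error at each step will be controlled, locally uniformly, by the earlier errors and by a new one that is as small as we like. Each point is involved in finitely many steps, so the tolerances can be fixed in advance.

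Let $x \in X_l$. If $l$ has no predecessor at $x$, any admissible map with the right derivative is a local solution. Otherwise, let $j$ be the predecessor. Choose an admissible map $e$ to $E_{jl}$, whose derivative at $x$ is the projection. Subtract from it the function of $(b, \pi_j)$ that agrees with it on $U_{\pi_j}$. This changes the derivative only slightly, since $U_{\pi_j}$ is almost tangent to $V_j$. Then $(\pi_j, e)$ satisfies the first two equalities for all the relevant $i \leq j$, because $U_{\pi_i} \subset U_{\pi_j}$. By (P), we obtain $\pi_l$.

Use coordinates $(v,y)$ on $V_j \oplus E_{jl}$. The submanifold $U_{\pi_j} \subset U_{\pi_l}$ is given by $y=0$, and the multiplier of $e$ vanishes along it. Hence
$$f_j + q_{jl} - f_l = y \cdot N y$$
for a holomorphic matrix $N$. This matrix is small along $X$, because the Hessian of $f_l$ is the restriction of $H$ to $TU_{\pi_l}$. Set $F_s = f_l + s\, y \cdot Ny$. By induction, $F_s$ is the same for all the relevant indices $j<l$. We have $\del F_s/\del y = M_s y$ with $M_s$ invertible, so the vector field $\zeta_s = -\bigl((M_s^T)^{-1} N y\bigr) \cdot \del/\del y$ satisfies
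$$\zeta_s F_s = -\del F_s/\del s.$$
It is tangent to $E_{il}$ and vanishes on $V_i$, for all the relevant $i \leq j$. Patch these vector fields by (P), using zero where there is no predecessor. The result vanishes on $X$, so its time-one flow $\psi$ is defined near $X_l$. The derivative of $\psi$ along $X$ is close to the identity, and $F_1 \circ \psi = f_l$. We replace $\pi_l$ by $\psi \circ \pi_l$.

\smallskip
{\em Step 2: the higher terms.} Start with $S^i = S_{\pi_i}$. By Proposition~\ref{prop:effective}(c),
\begin{equation}
\label{eq:red}
\red S^j = S^i \quad \text{near } X_i \cap X_j, \text{ for all } i<j.
\end{equation}
We will keep this relation while modifying the potentials. Assume that $S^j = S^i + S_{E_{ij}}$ holds for $j<l$, and that for $j=l$ it holds in form degrees less than $k$. By Step 1, we can start with $k=1$. Near $X_j \cap X_l$, let
$$\Delta = (S^l - S^j - S_{E_{jl}})_k.$$
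This does not depend on the choice of $j<l$.

Work near a point where $l$ has predecessor $j$. Both $S^l$ and $S^j + S_{E_{jl}}$ satisfy \eqref{eq:master}, and comparing the two equations in form degree $k$ gives $\delta_{f_l} \Delta = 0$. Modulo form degrees above $k$, we have $S^l|_{\eta=0} = S^j + q_{jl} + \Delta|_{\eta=0}$, whose critical value is $S^j + \Delta|_{y=\eta=0}$. Thus \eqref{eq:red} gives $\Delta|_{y=\eta=0} = 0$.

Let $\kappa = \eta \cdot \del/\del y$. Since $f_l = f_j + q_{jl}$, we have
$$\delta_{f_l} \kappa + \kappa\, \delta_{f_l} = y \cdot \frac{\del}{\del y} + \eta \cdot \frac{\del}{\del \eta}.$$
It follows that
$$T = -\kappa \int_0^1 \Delta(v, \theta, sy, s\eta)\, \frac{ds}{s}$$
solves $\delta_{f_l} T = -\Delta$. Moreover, $T$ vanishes when the odd variables of $E_{il}$ are set to zero, for all the relevant $i \leq j$. By (P), we get an element $T$ with these properties near $X_l$. Cut it off outside a small neighborhood of $X_l$.

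Apply the gauge transformation $T$ to $S^l$, and also to every $S^{l'}$ with $l'>l$, viewing $T$ as independent of the variables of $E_{ll'}$. By Lemma~\ref{lem:equivariant}, all the relations \eqref{eq:red} survive. The desired equality for $S^l$ now holds in form degree $k$ as well. After $\dim B$ steps we pass to the next $l$. The process is locally finite.
\end{proof}

\section{Categories from potentials}
\label{sec:categories}

All sheaves of categories will take values in the $\infty$-category of small $\Z/2$-graded dg (or, equivalently, $A_\infty$) categories over $\C$, up to Morita equivalence. This $\infty$-category is compactly generated, and $X$ is paracompact and finite-dimensional. Hence sheafification preserves stalks, and equivalences of sheaves can be detected on stalks; see \cite[Section 7.2]{HTT}.

\subsection{Formality}
We need the following form of Kontsevich's theorem.

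\begin{theorem}[Sections 6 and 7 in \cite{Kontsevich}]
\label{thm:formality}
There is an $L_\infty$ morphism $(\cU_k)_{k \geq 1}$ from polyvector fields on $\C^n$ to polydifferential Hochschild cochains, with the following properties.

$(a)$ The map $\cU_1$ is the Hochschild-Kostant-Rosenberg map. Each $\cU_k$ is $\operatorname{GL}(n)$-equivariant. For $k \geq 2$, it vanishes if one of its arguments is a linear vector field.

$(b)$ If $\sigma_i$ is an $r_i$-vector field, then $\cU_k(\sigma_1, \dots, \sigma_k)$ has $m = \sum r_i - 2k+2$ inputs. It is a sum over graphs with $k$ interior vertices, labelled by the $\sigma_i$, and $m$ boundary vertices, labelled by the inputs. There are $r_i$ edges from the $i$th interior vertex to distinct other vertices, and each edge differentiates the label of its target. The weight of a graph is the integral of the product of the angle forms of its edges, over the $(2k+m-2)$-dimensional space of configurations in the closed upper half-plane, modulo translation and scaling.
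\end{theorem}

The identities involved are universal identities between derivatives, so they hold for holomorphic germs with smooth parameters.

Let $S$ be a potential. The term $S_k$ has odd degree $2k-1$ in the dg Lie algebra of forms with values in polyvector fields. Hence, if $\mu$ denotes multiplication, the formula
\begin{equation}
\label{eq:m}
m^S = d + \mu + \sum_{k \geq 1} \frac{1}{k!}\, \cU_k(S, \dots, S)
\end{equation}
defines a $\Z/2$-graded curved $A_\infty$ structure $(m_0, m_1, \dots)$ on $\A_V$. The sum is finite: a term of form degree $r$ has $r - 2k+2 \geq 0$ inputs, and $r \leq \dim B$. The terms of form degree zero are $\mu$ and $f$, and those of form degree one are $d$ and $\xi$.

By Theorem~\ref{thm:formality}(a), the structure does not depend on the trivialization of $V$. Indeed, a change of trivialization adds a linear vector field to $S$, which contributes only through $\cU_1$, where it compensates for the change in $d$. The function $1$ is a strict unit, because a graph with no edge into some boundary vertex has weight zero: its integrand is pulled back from a space of lower dimension.

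\subsection{Twisted complexes}
Let $n$ be the rank of $V$. A {\em twisted complex} is a pair $(M, \alpha)$. Here, $M$ is a smooth bundle of finite-dimensional graded right $\Cl_n$-modules on $B$. In each frame, $\alpha$ is an odd element of $\End_{\Cl_n}(M) \otimes \A_V$, which transforms as a connection form and satisfies
\begin{equation}
\label{eq:twisted}
\sum_{k \geq 0} m_k(\alpha, \dots, \alpha) = 0.
\end{equation}
The morphisms are the sections of $\Hom_{\Cl_n}(M,M') \otimes \A_V$. As usual, inserting the elements $\alpha$ in the $m_k$ in all possible ways gives an uncurved $A_\infty$-category. If $S$ is defined near $X$, we take germs along open subsets of $X$, and obtain a presheaf of categories $\Tw(S)$ on $X$.

We fix the sign conventions so that, when $S=f$ does not depend on $b$, Equation~\eqref{eq:twisted} reads $d\alpha + \alpha^2 = f$. (The opposite sign of $f$ corresponds to the symmetry $S_k \mapsto (-1)^{k-1}S_k$ of the master equation.) If $B$ is a point, we get $\Cl_n$-linear matrix factorizations, and the associated sheaf is $\MF(V,f)$.

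\begin{proposition}
\label{prop:local}
Let $S$ be gauge equivalent to $S_{\pi}$. Let $x \in X$ and $b_0 = t(x)$.

$(a)$ Near $x$, the sheaf associated to $\Tw(S)$ is equivalent to the pull-back of $\MF(V_{b_0}, f_{b_0})$ under the map $x' \mapsto \pi(b_0, x')$.

$(b)$ Restriction to the fiber over $b_0$ is an equivalence between the stalks at $x$.
\end{proposition}

\begin{proof}
Take $b_0 = 0$, trivialize $V$, and pull $S$ back by the map $(b,s) \mapsto sb$, for $s \in [0,1]$. Formula~\eqref{eq:m} commutes with pull-back. Over $B \times [0,1]$ it takes the form $m(s) + ds\,(\del_s + c(s))$. Here $m(1) = m^S$, whereas $m(0)$ is the structure associated to the constant potential $f_0$. The part of the $A_\infty$ relations that involves $ds$ says that the family $m(s)$ is parallel for $\del_s + c(s)$, where the cochain $c(s)$ acts as a coderivation of the bar construction.

We integrate this equation. The part of $c(s)$ of form degree zero is a holomorphic vector field that vanishes at $b=0$, so its flow exists for small $b$. This flow is parallel transport along rays. The rest of $c(s)$ has positive form degree, and contributes finitely many iterated integrals. We obtain an $A_\infty$ isomorphism $(\Phi_0, \Phi_1, \dots)$ between $m(0)$ and $m(1)$, with finitely many components, and with $\Phi_0$ nilpotent. It identifies the categories of twisted complexes, by $\alpha \mapsto \sum \Phi_k(\alpha, \dots, \alpha)$. It is the identity over $b=0$. By Proposition~\ref{prop:effective}(b), it matches the point $(t(x'), \pi(0,x'))$ with $\iota(x')$.

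We may therefore assume that $S = f_0$. Consider the functor that views a matrix factorization as a twisted complex independent of $b$. It is fully faithful on all stalks, by the Poincar\'e lemma in $b$. To see that it is essentially surjective, contract a small ball in $B$ to its center, and pull back a twisted complex to get $\alpha(s) + ds\, \beta(s)$. The linear equation $\del_s G = -\beta G$, with $G(0)=1$, has an invertible even solution, and this conjugates $d + \alpha(0)$ to $d + \alpha(1)$. This proves (a). Restriction to the fiber is a left inverse to our functor, which proves (b).
\end{proof}

\section{A stabilization property}
\label{sec:stab}

The formality morphism does not respect products in general. It does when one factor is the quadratic potential \eqref{eq:SE}, and this is what will make the gluing strict.

\begin{lemma}
\label{lem:product}
Let $S$ be a potential on $V$, and $E$ a quadratic bundle with connection. Let $\star$ be the Moyal product on $\A_E$ with
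\begin{equation}
\label{eq:moyal}
y_a \star y_b - y_b \star y_a = -R_{ab}.
\end{equation}
Then the operations of $m^{S+S_E}$ are given, with the Koszul signs, by
$$m_k(a_1 \otimes g_1, \dots, a_k \otimes g_k) = m^S_k(a_1, \dots, a_k) \otimes (g_1 \star \dots \star g_k),$$
except that $q$ is added to the function $f$ in $m_0$, and the connection $\nabla = d - \omega y \cdot \del/\del y$ acts on the second factor in $m_1$.
\end{lemma}

\begin{proof}
The linear vector field $-\eta \cdot \omega y$ contributes only through $\cU_1$. Consider then a graph with $k$ interior vertices labelled by $S$, $i$ labelled by $q$, and $j$ labelled by the bivector $R$, and with $m$ boundary vertices. If the operator is non-zero, the edges from $S$-vertices end at $S$-vertices or on the boundary. The edges from $R$-vertices end at $q$-vertices or on the boundary, since neither $R$ nor $S$ depends on $y$.

Suppose that $2k+m \geq 2$. Forgetting the $q$- and $R$-vertices is then a map of configuration spaces, with fibers of dimension $2i+2j$. The angle forms of the edges from $S$-vertices come from the base, and there are only $2j$ other edges. Hence the weight vanishes unless $i=0$. In that case each $R$-vertex is joined to two boundary vertices. Integrating over its position gives a universal constant, independent of all the other points. The $R$-vertices therefore exponentiate to the iterated Moyal product, and the rest of the graph contributes to $m^S$. When $k=0$, the base has dimension $m-2$ and carries no forms, so $m=2$ and we get the term $\mu \otimes \star$.

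Suppose instead that $k=0$ and $m \leq 1$. Counting edges gives $2j = 2(i+j)+m-2$, so $i=1$ and $m=0$. An $R$-vertex needs two distinct targets, so $j=0$. This leaves the term $q$.

We have shown that the commutator in \eqref{eq:moyal} is a universal multiple of $R_{ab}$. To find the multiple, take $V=0$. We have $\nabla^2 y = -Ry$, and the $A_\infty$ relation $\nabla^2 = -[q, \cdot\,]_{\star}$ forces \eqref{eq:moyal}.
\end{proof}

Let $\Sp$ be a spinor bundle for $E$, and set
$$\alpha_{\Sp} = \tfrac12 \sum \omega_{ab}\gamma_a \gamma_b + \sum y_a \gamma_a.$$
The element $\sum y_a \gamma_a$ is parallel, and by \eqref{eq:moyal} its square is $q - \frac12 \sum R_{ab}\gamma_a\gamma_b$. The last term cancels the curvature of $\Sp$, so
\begin{equation}
\label{eq:spinor}
\nabla \alpha_{\Sp} + \alpha_{\Sp} \star \alpha_{\Sp} = q.
\end{equation}

\begin{proposition}
\label{prop:knorrer}
The formulas
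$$(M, \alpha) \mapsto (M \otimes \Sp, \ \alpha \otimes 1 + 1 \otimes \alpha_{\Sp}), \qquad \phi \mapsto \phi \otimes 1$$
define a strict functor $K_{\Sp}: \Tw(S) \to \Tw(S+S_E)$, and we have $K_{\Sp'} \circ K_{\Sp} = K_{\Sp \otimes \Sp'}$. For the potentials in Proposition~\ref{prop:split}, these functors are Morita equivalences on stalks.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:product} and strict unitality, an operation $m_k$ with $k \geq 3$ vanishes if one of its inputs is $1 \otimes \alpha_{\Sp}$. Under $m_2$, this element supercommutes with everything of the form $\phi \otimes 1$. Thus \eqref{eq:twisted} for the new object is the sum of \eqref{eq:twisted} for $\alpha$ and of \eqref{eq:spinor}, and the operations on morphisms are unchanged. The composition law holds because $\alpha_{\Sp \otimes \Sp'} = \alpha_{\Sp} \otimes 1 + 1 \otimes \alpha_{\Sp'}$.

By Proposition~\ref{prop:local}(b), the last claim can be checked in a single fiber. There, $K_{\Sp}$ is a composition of functors that add one square to $f$ and one generator to the Clifford algebra. Any two consecutive ones compose to the periodicity equivalence between the matrix factorizations of $f$ and those of $f + y_1y_2$ \cite{Knorrer}, tensored with a Clifford algebra. By the two-out-of-six property, each of them is an equivalence.
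\end{proof}

\section{Gluing}
\label{sec:gluing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\em Construction.} Represent the categorical orientation by a flag system with spinor bundles $\Sp_{ij}$, and choose potentials $S^i$ as in Proposition~\ref{prop:split}. Thicken the $X_i$ to a locally finite open cover $(O_i)$ on which all the data and relations are still defined.

Consider the non-empty open sets $O$ that lie in some $O_i$, and let $j(O)$ be the largest such $i$. Assign to $O$ the category $\Tw(S^{j(O)})(O)$. If $O' \subset O$, then $j(O') \geq j(O)$. We take the restriction functor to be ordinary restriction, followed by $K_{\Sp_{j(O)j(O')}}$ if the indices differ. By Proposition~\ref{prop:knorrer}, and the associativity of the isomorphisms $\Sp_{ij} \otimes \Sp_{jk} \cong \Sp_{ik}$, this is a presheaf on a covering sieve. We define $\MF_X$ to be the associated sheaf on $X$.

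Over $O_i$, the functors $K_{\Sp_{ij}}$ give a map $\Tw(S^i) \to \MF_X$, which is an equivalence on stalks. By Proposition~\ref{prop:local}, the sheaf $\MF_X$ is locally equivalent to $\MF(U,f)$ for the charts $\pi_i(b, \cdot)$. On stalks, changing $b$ amounts to pull-back by parallel transport, and changing $i$ to a Kn\"orrer functor. Finally, any two critical charts become locally isomorphic after adding squares \cite[Section 2.3]{Joyce}. Hence the same statements hold for every chart.

\smallskip
{\em Invariance.} Suppose we have two sets of choices, with concordant flag systems. If they use different embeddings $t: X \to B$ and $t': X \to B'$, pull both back to $B \times B'$, using the embedding $(t,t')$. By Proposition~\ref{prop:local}(b), this does not change either sheaf.

Now carry out the whole construction over $X \times [0,1]$, embedded in $B \times B' \times \R$, using the concordance. Each choice in Section~\ref{sec:master} was either a relative smoothing or an application of (P). We can therefore make it agree with the given choices near the two ends. (In collars where the flag system is a product, we interpolate from the given approximations to ones as accurate as the rest of the concordance requires.)

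We obtain a sheaf on $X \times [0,1]$ that restricts to the two given sheaves. By Proposition~\ref{prop:local}(a), it is locally pulled back from $X$. By proper base change, and since the interval is contractible, its push-forward to $X$ maps by an equivalence to its restriction to each slice $X \times \{s\}$; see \cite[Section 7.3]{HTT}.
\end{proof}

\section{Periodic cyclic homology}
\label{sec:cyclic}

In this section we have a polarization $V$ of even rank $n$, and $S = S_{\pi}$ is a single potential. Since $\Cl_n$ is a graded matrix algebra, we drop it from the definition of $\Tw(S)$.

\subsection{Definition}
Over a small open set in the total space of $V$, consider the normalized Hochschild chains $\phi_0 \otimes \dots \otimes \phi_l$ of the category of twisted complexes, relative to the forms on $B$. We complete this complex in two standard ways. First, we replace the tensor power of $\A_V$ by the functions on the formal neighborhood of the diagonal in the fiber product $V^{l+1}$. Second, we take the direct product over $l$, which gives chains of the second kind \cite{PP}. The operations $m_k$ are polydifferential, so the Hochschild differential $\mathsf{b}$ and the Connes operator $\mathsf{B}$ extend to the completion. We let $\CP_X$ be the restriction to $X$ of the sheaf of Laurent series in $u$ with coefficients in these chains, with differential $\mathsf{b} + u\mathsf{B}$.

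\subsection{The comparison}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
We will use the following observation twice. Suppose that the differential on a product $\prod_l C_l$ is the sum of a contractible differential that lowers $l$ by one, and of terms that do not lower $l$. Then the complex is acyclic, because the series in the perturbation lemma converges in the product.

\smallskip
{\em Step 1: from the category to the algebra.} Inserting the elements $\alpha$ in all possible ways, and taking the supertrace, maps our chains to the similarly completed chains of the curved algebra $(\A_V, m^S)$. This map commutes with $\mathsf{b}$ and $\mathsf{B}$. It does not depend on frames, because inserting a form on $B$ gives a degenerate chain. Filter its cone by powers of $u$, and by form degree on $B$. On the associated graded, the part of the differential that lowers $l$ is the cone of the ordinary trace map for free graded modules. This is contractible by Morita invariance, so our map is a quasi-isomorphism.

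\smallskip
{\em Step 2: from the algebra to forms.} We use the formality theorem for chains. Shoikhet \cite{Shoikhet} extended the Hochschild-Kostant-Rosenberg map, from chains to forms on $\C^n$, to a morphism of $L_\infty$-modules over polyvector fields. These act on chains through $\cU$, and on forms by the Lie derivative $L$. The morphism is polydifferential and $\operatorname{GL}(n)$-equivariant, and its higher components vanish on linear vector fields \cite{Dolgushev}. It intertwines $\mathsf{B}$ with the de Rham differential $d_V$ \cite{Willwacher}.

Twist this morphism by $S$. A term with $k$ copies of $S$, of total form degree $r$ on $B$, sends a chain of length $l$ to a fiberwise form of degree $l + 2k - r \leq n$. Thus only finitely many $k$ and $l$ contribute. We get a chain map to
\begin{equation}
\label{eq:forms}
\bigl( \A_V[dv]\uu, \ d + L_S + u\, d_V \bigr).
\end{equation}
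Filter its cone as in Step 1. The part of the differential that lowers $l$ is now the cone of the Hochschild-Kostant-Rosenberg map, so this is again a quasi-isomorphism. (Compare \cite{CT}.)

\smallskip
{\em Step 3: removing the higher terms.} Let $I_{\sigma}$ denote contraction with a polyvector field $\sigma$. Contractions commute with each other, and we have the Cartan formulas $L_S = [d_V, I_S]$ and $[L_S, I_S] = I_{[S,S]}$. Therefore
$$e^{-I_S/u} (d + u\, d_V)\, e^{I_S/u} = d + u\, d_V + L_S + u^{-1} I_{dS + \frac12[S,S]},$$
where the left side stands for its terminating expansion in commutators. The last term vanishes by the master equation.

Since $S - f$ is nilpotent, $\exp(I_{S-f}/u)$ is a well-defined automorphism. It takes the differential in \eqref{eq:forms} to $e^{-f/u}(d + u\, d_V)e^{f/u}$. After rescaling $dv$ by $u$, we obtain
\begin{equation}
\label{eq:total}
\bigl( \A_V[dv]\uu, \ \mathsf{d} + u^{-1} \mathsf{d}f \wedge \bigr), \qquad \mathsf{d} = d + d_V.
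\end{equation}
Under a change of trivialization, the exponential acquires the factor $\exp(I_{\theta \cdot g^{-1}dg\, v}/u)$. This supplies the second term in the rule $dv' = g\, dv + dg\, v$. Hence \eqref{eq:total} is, globally, the twisted de Rham complex of the total space of $V$.

\smallskip
{\em Step 4: vanishing cycles.} Near a point of $X$, parallel transport along rays gives a projection from the total space to a fiber $U = V_{b_0}$, and this preserves $f$. By the Poincar\'e lemma in $b$, pull-back is a quasi-isomorphism from $(\Omega^{\bullet}_U\uu, d_V + u^{-1}d_Vf_{b_0} \wedge)$ to \eqref{eq:total}. Two such projections differ by a family of isomorphisms of charts. Near any point, this family is homotopic to a constant one, through families that agree on $X$. By the homotopy formula, the transition map is the pull-back under a parallel transport map $\psi$.

By the local form of the theorem of Sabbah and Saito \cite{SS}, the complex on $U$, shifted by $n$, is isomorphic to $\PV_{U,f_{b_0}} \otimes \C\uu$. Once we fix logarithms of the monodromy eigenvalues, the isomorphism is natural in the pair $(U, f_{b_0})$; see also \cite{GS}. Perverse sheaves satisfy descent. Hence the shift of \eqref{eq:total} by $n$ is obtained by gluing the sheaves $\PV \otimes \C\uu$ along the maps $\psi$.

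It remains to recognize this gluing. On a triple overlap, the composition of the maps $\psi$ is the holonomy around a small loop in $B$. This is an automorphism of a chart that is isotopic to the identity through such automorphisms. The determinant of any automorphism of a chart is $\pm 1$ at the points of $X$ \cite[Section 3]{BBDJS}, so here it is $1$. Therefore the canonical bundles of the charts glue, along the maps $\psi$, to an orientation in the sense of \cite{Joyce}. This is the orientation we denoted by $\det V^*$. By \cite[Theorem 6.9]{BBDJS}, its perverse sheaf is precisely the one obtained by gluing the $\PV$ along the maps $\psi$. Since $n$ is even, the shift does not affect the $\Z/2$-grading.
\end{proof}

\section{Three-manifold invariants}
\label{sec:three}

Let $X = \Xirr(Y)$. We use the Fredholm function from Example~\ref{ex:cs}, stabilized by the function $\frac12\sum z_n^2$ on $\ell^2$. This does not change the critical locus or its d-critical structure. We scale the Chern-Simons functional so that its Hessian is $\pm \int \tr(a \wedge d_A a')$; the sign will be fixed in Lemma~\ref{lem:agree}. In this section, $\ell^2$ always carries its standard symmetric bilinear form.

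\subsection{The orientation}
Let $\cH \to X$ be the bundle of tangent spaces, with the Chern-Simons part completed in the $L^2_{1/2}$ norm. The Hessian is a continuous family $H$ of bounded symmetric Fredholm forms on $\cH$.

\begin{lemma}
\label{lem:framing}
There is a decomposition $H = H' + C$, with $H'$ non-degenerate and $C$ compact, which is canonical up to homotopy.
\end{lemma}

\begin{proof}
Choose a metric on $Y$, and a reduction to $\operatorname{SO}(3)$ of the universal adjoint bundle on $X \times Y$. Write each connection as $A = A' + i\phi$ with $A'$ and $\phi$ real, and set $\bar A = A' - i\phi$. Let $\langle \cdot, \cdot \rangle$ be the complex bilinear extension of the $L^2$ product. On the $L^2_{1/2}$ completion of $\Omega^1 \oplus \Omega^0$, consider the quadratic form
$$\widehat H(a, \chi) = \pm \langle a, *d_A a \rangle + 2 \langle a, d_{\bar A} \chi \rangle.$$
Since $A$ is flat, this is the orthogonal sum of the Chern-Simons Hessian on the Coulomb slice, and of a hyperbolic form on $d_A \Omega^0 \oplus \Omega^0$. The latter is non-degenerate because $A$ is irreducible.

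The orthogonal group of $\ell^2$ retracts onto that of a real Hilbert space, so it is contractible \cite{Kuiper}. Hence the hyperbolic summand is isometric to $X \times \ell^2$, uniquely up to homotopy. This identifies $\widehat H$ with $H$.

Replacing $A$ and $\bar A$ by $A'$ gives the form of a real self-adjoint elliptic operator $D_{A'}$. Let $H'$ be the form of $D_{A'} + i$, which is invertible. The difference $\widehat H - H'$ has order zero, so it is compact on $L^2_{1/2}$. Any two sets of choices are homotopic.
\end{proof}

Let $N \to X$ be a quadratic line bundle, to be specified below. Using \cite{Kuiper} again, identify $(\cH, H')$ with $N \oplus \ell^2$. Choose a locally finite cover of $X$ by compact sets $X_i$. Choose integers $n_1 \leq n_2 \leq \dots$ tending to infinity such that, over $X_i$, the form $C$ has norm less than $1/2$ on
$$Q_i = \{z \in \ell^2 \mid z_1 = \dots = z_{n_i} = 0\}.$$
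The forms $H' + sC$ are non-degenerate on $Q_i$ for all $s \in [0,1]$. Letting $s$ go to zero deforms the bundles $E_{ij}$ to the trivial bundles $\C^{n_j - n_i}$, compatibly with direct sums. Thus they acquire spinor bundles, with associative product isomorphisms.

The annihilators of the $Q_i$ are spanned by $N^*$ and by the coordinate functions. Since $\F$ is dense in $\cH^*$, we can move these into $\F$ by a small perturbation, subject to locally finitely many open conditions. The result is a categorical orientation $\mathfrak{o}_N$. Running the same construction over $X \times [0,1]$ shows that it depends only on the isomorphism class of $N$.

We may take $X_1$ to contain any given compact set $K$ in its interior, and the other $X_i$ to miss $K$. We may also take $n_1$ to be odd. Then, near $K$, the class $\mathfrak{o}_N$ comes from a polarization $V \cong N \oplus \C^{n_1}$ of even rank.

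The canonical bundle of the d-critical locus is, topologically, the determinant line of the Hessians. The path $H' + sC$ trivializes it. In this trivialization, the orientation $\det V^*$ is the square root given by $N$ and its quadratic form. In particular, it extends over all of $X$, and every orientation of $X$ in the sense of \cite{Joyce} arises from exactly one isomorphism class of $N$.

\subsection{Comparison with Heegaard splittings}

\begin{lemma}
\label{lem:agree}
For one choice of sign, the Chern-Simons functional induces the same d-critical structure on $\Xirr(Y)$ as the Lagrangians $L_0, L_1 \subset \Xirr(\Sigma)$ of a Heegaard splitting.
\end{lemma}

\begin{proof}
Write $Y$ as the union of two handlebodies and a collar $[0,1] \times \Sigma$. Take a Darboux chart in $\Xirr(\Sigma)$, in which $L_0$ is the zero section $U$, and $L_1$ is the graph of $df$. Choose a holomorphic family of flat connections on $\Sigma$ representing the points of this chart. Over $L_0$ and $L_1$, extend it to holomorphic families of flat connections on the respective handlebodies.

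For $q \in U$, let $\gamma_q$ be the path $s \mapsto (q, s\, df(q))$, reparametrized to be constant near its ends. Placing $\gamma_q$ on the collar gives a connection $A(q)$ on $Y$, holomorphic in $q$. Modulo the ideal generated by $df$, it is flat, with holonomy $q$. Thus $q \mapsto A(q)$ is a map $j$ as in \eqref{eq:dcrit}.

The curvature of $A(q)$ is $ds \wedge \del_s \gamma_q$ on the collar, and zero elsewhere. The symplectic form on $\Xirr(\Sigma)$ is $\int_{\Sigma} \tr(a \wedge a')$. Hence the first variation of the Chern-Simons functional along this family is, up to a universal sign, that of the symplectic action of $\gamma_q$. By Example~\ref{ex:lag}, this action is $f(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The sheaf $P^{\bullet}(Y)$ is the perverse sheaf of the d-critical locus $L_0 \cap L_1$, for the orientation given by the spin structures on the Lagrangians \cite[Section 8.4]{AM}. The comparison of sign bundles under stabilization in \cite[Sections 5 and 7.2]{AM} shows that the isomorphism class of this orientation does not depend on the splitting. By Lemma~\ref{lem:agree}, it is an orientation of our d-critical locus, so it corresponds to a unique $N$.

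We take $\mathfrak{o}_N$ as the preferred categorical orientation. Both it and the Fredholm function are determined by the oriented manifold $Y$, so part (a) follows from Theorem~\ref{thm:main}.

Near a compact set $K$, Theorem~\ref{thm:cyclic} identifies the sheaf of periodic cyclic chains with $P^{\bullet}(Y) \otimes \C\uu$. The sheaf $P^{\bullet}(Y)$ is constructible for an algebraic stratification \cite[Section 8.4]{AM}. Let $K$ be a large sublevel set of a proper, non-negative, semialgebraic function on $\Xirr(Y)$. By semialgebraic triviality, restriction to $K$ is an isomorphism on hypercohomology. This proves (b).
\end{proof}

\begin{example}
If $Y$ is not sufficiently large, then $\Xirr(Y)$ is finite, and $\mathcal{C}(Y)$ is a product of categories of matrix factorizations of isolated singularities. For a Brieskorn sphere $\Sigma(p,q,r)$, all the critical points are non-degenerate, and we get $(p-1)(q-1)(r-1)/4$ copies of the category of finite $\Z/2$-graded complexes. The gluing becomes essential when the character variety has positive dimension.
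\end{example}

\section{Further directions}
\label{sec:further}

\subsection{Extensions}
There are several problems that we have not addressed:
\begin{itemize}
\item Sections~\ref{sec:categories} and \ref{sec:stab} use little beyond the conclusion of Proposition~\ref{prop:split}. We expect that such potentials exist on the analytification of any $(-1)$-shifted symplectic scheme;
\item To obtain the full $2$-category of \cite{KR}, one needs composition functors for triples of Lagrangians;
\item The category $\mathcal{C}(Y)$ is of the type proposed in \cite{KR}. A different, gauge-theoretic candidate is the Fukaya-Seidel category of the complex Chern-Simons functional \cite{Haydys}. The latter should also see trajectories between flat connections with different Chern-Simons values.
\end{itemize}

\subsection{An open question}
For three-manifolds, the categorical orientation came from the fact that the Hessian is real up to compact operators. This argument is not available in Example~\ref{ex:cy}.

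\begin{question}
Does every moduli space of stable sheaves on a Calabi-Yau threefold have a preferred categorical orientation?
\end{question}

\end{document}
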